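\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem 1.1}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Smooth 4-manifolds are quotients of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

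\begin{abstract}
M. Gromov asked whether every closed smooth $n$-manifold is PL homeomorphic to the quotient of $\HH^n$ by a discrete group of isometries. This is known for surfaces and for orientable 3-manifolds, but in dimension four only particular examples had been found. We give a positive answer in dimension four. In fact every closed, connected, smooth 4-manifold, orientable or not, is the quotient of $\HH^4$ by a finite index subgroup of a single arithmetic lattice, the Coxeter group $[5,3,3,4]$.
\end{abstract}

\maketitle

\section{Introduction}

A closed $n$-manifold $M$ \emph{underlies a hyperbolic orbifold} if it is homeomorphic to $\HH^n/\Gamma$ for a discrete group of isometries $\Gamma$, which is allowed to have torsion. M. Gromov \cite{Gro14} asked whether every closed smooth manifold arises in this way, up to PL homeomorphism. D. Panov and A. Petrunin \cite[\S 2]{PP12} sharpened the question by asking whether, in each dimension, the finite index subgroups of one lattice suffice.

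For surfaces both questions are easy. For orientable 3-manifolds they are answered by the \emph{universal group} of Hilden, Lozano, Montesinos and Whitten \cite{HLMW87}, whose construction rests on the theory of universal links. Every closed, orientable 3-manifold covers $S^3$ with branching of orders $1$, $2$ and $4$ over the Borromean rings, and the corresponding orbifold is hyperbolic.

Much less has been known in dimension four. Panov and Petrunin \cite{PP12} realized every finitely presented group as the fundamental group of a compact quotient of $\HH^4$, but their quotients have non-manifold points. The 4-sphere is obtained by doubling a Coxeter polytope. Stover \cite{Sto25} realized $\CP^2$ with the help of a computer, reported examples for $S^2\times S^2$, and asked about simply connected 4-manifolds in general. Lin and Martelli \cite{LM26} have since constructed infinitely many symplectic examples.

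We answer the questions of Gromov and of Panov and Petrunin for all closed 4-manifolds. Let $\Lambda$ be the symmetry group of the tessellation of $\HH^4$ by regular right-angled 120-cells. This is the Coxeter group $[5,3,3,4]$, a cocompact arithmetic lattice \cite{Vin67}.

\begin{thm}\label{thm:main}
Let $M$ be a closed, connected, smooth 4-manifold. Then $M$ is PL homeomorphic to $\HH^4/\Gamma$ for a finite index subgroup $\Gamma$ of $\Lambda$. The index can be taken arbitrarily large.
\end{thm}

This also settles Stover's question.

\begin{cor}\label{cor:top}
A closed, connected, topological 4-manifold underlies a hyperbolic orbifold if and only if it is smoothable.
\end{cor}

Our strategy comes from Stagner's construction of filling links \cite[\S 4]{Sta21}. He finds a universal branch set \emph{inside} an arithmetic link, lets the rest of the link have trivial monodromy, and so transports the arithmetic structure to every 3-manifold. The point is that the rest of the link never has to be understood. We do the same one dimension higher, with the singular set of an arithmetic orbifold in place of the link. Here there is no known universal object to recognize by computer, and the work lies in building one into the singular set.

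The proof has three steps. In Section 2, we construct right-angled polytopes in $\HH^4$ whose facets are as small as we like in a precise topological sense. In Section 3, we use them to write $\RR^4$ as a quotient of $\HH^4$ so that the singular set contains a prescribed periodic 2-complex. In Section 4, we show that every closed surface in $\RP^4$ can be moved into a quotient of this complex, and we conclude with the branched covering theorems of Iori and Piergallini \cite{IP02} and of Bais, Piergallini and Zuddas \cite{BPZ25}. The tools are reflection groups, PL topology and link diagrams, and no computer calculation is needed.

\section{Polytopes with small facets}

\subsection{Notation and background}\label{ss:notation}

We work in the PL category \cite{RS72}, which for 4-manifolds is equivalent to the smooth one. The Coxeter simplices of $\Lambda$ triangulate $\HH^4$ and give a PL structure to its quotient by any subgroup of $\Lambda$.

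A simplex is identified with its set of vertices. We write $K'$ for the barycentric subdivision of a complex $K$, and $K^{(r)}$ for the $r$-th one. If $K$ triangulates a manifold, the \emph{dual cell} $D(v)$ of a vertex $v$ is its closed star in $K'$. For a simplex $\sigma$, the set $D(\sigma)=\bigcap_{v\in\sigma}D(v)$ is a ball of complementary dimension. A map of compact polyhedra is \emph{acyclic} if every point inverse has the integral homology of a point. By the Vietoris--Begle theorem, preimages of acyclic subpolyhedra under such a map are acyclic, and compositions of acyclic maps are acyclic.

By a \emph{polytope} we mean a convex union of cells of the 120-cell tessellation, not necessarily compact. All its dihedral angles are right, and the reflections in its facets belong to $\Lambda$. We use the following standard facts about reflection groups (see \cite{Dav08}). Let $\A$ be a set of facets of a polytope $\Pi$, and let $W_\A$ be the group generated by the reflections in them. Then $W_\A$ is a right-angled Coxeter group, in which two generators commute exactly when their facets meet. The union $W_\A\Pi$ is a polytope on which $W_\A$ acts with strict fundamental domain $\Pi$. The stabilizer of $x\in\Pi$ is generated by the reflections in the members of $\A$ containing $x$. Each facet of $W_\A\Pi$ is a union of translates of a single facet of $\Pi$ not in $\A$. If $\A$ contains all the facets, then $W_\A\Pi=\HH^4$.

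The \emph{nerve} $L$ of a compact polytope $P$ has a vertex $v$ for each facet $f_v$, and a simplex for each set of facets with a common point. It is a PL 3-sphere, and there is a canonical identification of $\partial P$ with $L$ taking $f_v$ to $D(v)$. Moreover $L$ is \emph{flag-no-square}: pairwise adjacent vertices span a simplex, and every 4-cycle has a diagonal. The last property holds because $\Lambda$ contains no copy of $\ZZ^2$. Links in a flag-no-square sphere are again flag-no-square spheres.

The goal of this section is the following statement.

\begin{prop}\label{prop:fine}
Let $P$ be a compact polytope with nerve $L$, invariant under a finite orientation-preserving subgroup $G$ of $\Lambda$. For every $r\geq 0$ there are a compact $G$-invariant polytope $P_r$ and a $G$-equivariant homeomorphism from $P_r$ to the cone on $L$ which carries each facet into a dual cell of $L^{(r)}$.
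\end{prop}

\begin{rmk}
Gaifullin \cite{Gai13} enlarges right-angled polytopes by reflections in order to obtain simplicial maps of nonzero degree from their nerves. We need homeomorphisms, so we must also control the point inverses.
\end{rmk}

The proof occupies \S\ref{ss:layer} and \S\ref{ss:dual}.

\subsection{Adding a layer}\label{ss:layer}

Let $L$ be a flag-no-square PL sphere of any dimension. For a simplex $\rho$ and a vertex $v\notin\rho$, let $\rho_v$ be the set of vertices of $\rho$ that are \emph{not} adjacent to $v$. We will often use the following observation:
\begin{equation}\label{eq:nested}
\text{if $u,v\notin\rho$ are adjacent, then $\rho_u\subset\rho_v$ or $\rho_v\subset\rho_u$.}
\end{equation}
Indeed, if $a\in\rho_u\setminus\rho_v$ and $b\in\rho_v\setminus\rho_u$, then $a,b,u,v$ is a 4-cycle with no diagonal.

Given a chain of nonempty simplices $\sigma_1\subsetneq\dots\subsetneq\sigma_k=\rho$, let $Z(L;\sigma_1,\dots,\sigma_k)$ be the following cell complex. It has one cell $s_1\times\dots\times s_k$ for each simplex $s_1\sqcup\dots\sqcup s_k$ of $L$ disjoint from $\rho$ such that every $s_i$ is nonempty and $\rho_v=\sigma_i$ for all $v\in s_i$.

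\begin{lem}\label{lem:acyclic}
The complex $Z(L;\sigma_1,\dots,\sigma_k)$ is acyclic.
\end{lem}

\begin{proof}
We use induction on $k$. If $k=1$, then $Z(L;\rho)$ is the full subcomplex on the vertices $v\notin\rho$ with $\rho_v=\rho$. Let $N$ be the full subcomplex on the remaining vertices. If $s$ is a simplex of $N$, then by \eqref{eq:nested} the sets $\rho_v$ with $v\in s\setminus\rho$ are nested proper subsets of $\rho$. Some $a\in\rho$ lies in none of them, and then $s$ lies in the star of $a$. Thus $N$ is the union of the stars of the vertices of $\rho$. Since $L$ is flag, any intersection of these stars is the star of a face of $\rho$, so $N$ is contractible. Now $Z(L;\rho)$ is a deformation retract of $L\setminus N$, and so is acyclic by Alexander duality.

Let $k>1$, and put $\alpha=\rho\setminus\sigma_1$. A vertex $v\notin\rho$ has $\rho_v=\sigma_1$ exactly when it lies in $\lk\alpha$ and is adjacent to no vertex of $\sigma_1$. So projection to the first factor defines a map
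\[
Z(L;\sigma_1,\dots,\sigma_k)\longrightarrow Z(\lk\alpha;\sigma_1),
\]
whose target is acyclic. Fix a simplex $s_1$ of the target. Then $\alpha$ is a simplex of $\lk s_1$, and no vertex of $\sigma_1$ lies in $\lk s_1$. If $u\notin\alpha$ is a vertex of $\lk s_1$, then $\rho_u$ is comparable with $\sigma_1$ by \eqref{eq:nested}. Hence for $i\geq2$ we have $\rho_u=\sigma_i$ if and only if $\alpha_u=\sigma_i\setminus\sigma_1$. The preimage of an interior point of $s_1$ is therefore
\[
Z(\lk s_1;\sigma_2\setminus\sigma_1,\dots,\sigma_k\setminus\sigma_1),
\]
which is acyclic by induction. The Vietoris--Begle theorem finishes the proof.
\end{proof}

Now let $P$ be a compact polytope with nerve $L$. Let $w_v$ be the reflection in the hyperplane $\bar f_v$ containing $f_v$, and put $w_\tau=\prod_{v\in\tau}w_v$ for a simplex $\tau$. Define
\[
P^+=\bigcup_\tau w_\tau P,
\]
where $\tau$ runs over the simplices of $L$, including the empty one.

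\begin{lem}\label{lem:layer}
The set $P^+$ is a compact polytope. Its nerve $L^+$ admits an acyclic simplicial map $\varphi\colon L^+\to L'$ which commutes with every symmetry of $P$.
\end{lem}

\begin{proof}
For $x\in P$, let $s(x)$ be the simplex $\{v:x\in f_v\}$. Every point of $P^+$ can be written as $w_\tau x$ with $\tau\cap s(x)=\emptyset$. The chambers containing it are the $w_\tau w_\beta P$ with $\beta\subset s(x)$. Such a chamber lies in $P^+$ if and only if $\tau\cup\beta$ is a simplex, that is, if and only if $\tau_v=\emptyset$ for all $v\in\beta$. So near $w_\tau x$, the set $P^+$ is an intersection of half-spaces bounded by the hyperplanes
\begin{equation}\label{eq:walls}
w_\tau\bar f_v=w_{\tau_v}\bar f_v,\qquad v\in s(x),\quad \tau_v\neq\emptyset .
\end{equation}
Being connected and locally convex, $P^+$ is a polytope. Its facets lie in the hyperplanes $w_\sigma\bar f_v$, where $\sigma$ is a nonempty simplex and $v\notin\sigma$ is adjacent to no vertex of $\sigma$, and all these hyperplanes occur. The word $w_\sigma w_vw_\sigma$ is reduced, and two reduced words for one element of a right-angled Coxeter group use each letter equally often. So the hyperplane determines the pair $(\sigma,v)$, and we may regard these pairs as the vertices of $L^+$.

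Let $\varphi(\sigma,v)$ be the barycenter of $\sigma$. By \eqref{eq:walls}, the simplices of $L^+$ are the sets $\{(\tau_v,v):v\in s\}$, where $s$ and $\tau$ are disjoint simplices of $L$ and $\tau_v\neq\emptyset$ for all $v\in s$. By \eqref{eq:nested} the sets $\tau_v$ form a chain $\sigma_1\subsetneq\dots\subsetneq\sigma_k$, so $\varphi$ is simplicial. Replacing $\tau$ by $\sigma_k$ changes none of the $\tau_v$. It follows that the preimage of an interior point of the corresponding simplex of $L'$ is $Z(L;\sigma_1,\dots,\sigma_k)$, and Lemma~\ref{lem:acyclic} applies. The construction involves no choices, so it is equivariant.
\end{proof}

\subsection{From acyclic maps to homeomorphisms}\label{ss:dual}

We need two known facts. The first is due to Cohen \cite[\S 5]{Coh67}. Let $\varphi\colon L\to K$ be a simplicial map of closed $n$-manifolds, with barycenters chosen so that $L'\to K'$ is also simplicial. Then $\varphi^{-1}(D(\sigma))$ is a manifold of dimension $n-\dim\sigma$ with boundary $\varphi^{-1}(\partial D(\sigma))$.

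The second is that an action of a finite group on a ball of dimension at most three, orientation-preserving in dimension three, is conjugate to the cone on its restriction to the boundary. In dimension three this follows from the orbifold theorem \cite{BLP05}. Indeed, coning off the boundary gives a non-free action on $S^3$, which is conjugate to an orthogonal one, and the ball is the complement of an invariant regular neighborhood of a fixed point.

\begin{lem}\label{lem:recognition}
Let a finite group $G$ act simplicially, preserving orientation, on triangulated 3-spheres $L$ and $K$. If $\varphi\colon L\to K$ is an equivariant acyclic simplicial map, then there is an equivariant homeomorphism $L\to K$ carrying each dual cell $D(v)$ into $D(\varphi(v))$.
\end{lem}

\begin{proof}
Each $\varphi^{-1}(D(\sigma))$ is a compact acyclic manifold. It has dimension at most two or is a 3-dimensional submanifold of $S^3$, so it is a ball, by Alexander's theorem in the second case. We define homeomorphisms $\varphi^{-1}(D(\sigma))\to D(\sigma)$ in order of increasing dimension of the balls. For one simplex $\sigma$ in each orbit, we use the second fact above to extend the map already defined on the boundary by coning, equivariantly under the stabilizer of $\sigma$. We then translate by $G$. Since $D(v)\subset\varphi^{-1}(D(\varphi(v)))$, the resulting homeomorphism is as required.
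\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fine}]
Put $P_0=P$ and $P_{r+1}=P_r^+$, and let $L_r$ be the nerve of $P_r$. An equivariant acyclic simplicial map $L_r\to L^{(r)}$ subdivides to one $L_r'\to L^{(r+1)}$, which we compose with the map $L_{r+1}\to L_r'$ of Lemma~\ref{lem:layer}. So such maps exist for all $r$. Lemma~\ref{lem:recognition} gives the required homeomorphism on $\partial P_r$, and we extend it by coning from an interior point fixed by $G$.
\end{proof}

\section{A lattice with a Euclidean quotient}

The Borromean orbifold of \cite{HLMW87} can be obtained by viewing a right-angled dodecahedron as a cube with subdivided faces. In this section we view a hyperbolic 4-orbifold as a 4-cube in a similar way. The new feature is that the cube has singular points in its interior.

\subsection{Flexible blocks}

A \emph{block} is a pair $(B,\Sigma)$, where $B$ is a 4-ball and $\Sigma$ is a subpolyhedron such that $\Theta=\Sigma\cap\partial B$ is a graph and $(\partial B,\Theta)$ has a collar in $(B,\Sigma)$.

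A \emph{hyperbolic structure} on a block consists of a polytope $\Pi$, an orientation-preserving subgroup $H<\Lambda$ preserving $\Pi$, and a homeomorphism $(\Pi/H,\partial\Pi/H)\to(B,\partial B)$, such that every point of $\Pi$ lying over $\Sigma$ has stabilizer of even order in $H$. We do not ask that $\Sigma$ be the whole singular set. The \emph{facets} of the structure are the images of the facets of $\Pi$. An ambient isotopy of $(\partial B,\Theta)$ extends over the collar, and so takes hyperbolic structures to hyperbolic structures.

\begin{defn}
A block is \emph{flexible} if $\partial B$ has a triangulation $K$, with $\Theta$ as a subcomplex, such that for every $r$ some hyperbolic structure has each of its facets inside a dual cell of $K^{(r)}$.
\end{defn}

A \emph{pattern} $A_1,\dots,A_m$ on $\partial B$ is either a decomposition into two 3-balls along a 2-sphere, or the decomposition into eight facets given by a homeomorphism with the boundary of the 4-cube. It is \emph{transverse} if $\Theta$ misses the triple intersections of the $A_i$, and meets the double intersections in finitely many points, near each of which $\Theta$ is an arc crossing transversally.

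\begin{lem}\label{lem:push}
Let $A_1,\dots,A_m$ be a transverse pattern. Let $K$ be the barycentric subdivision of a triangulation of $\partial B$ having $\Theta$ and the $A_i$ as subcomplexes. Then some ambient isotopy of $(\partial B,\Theta)$ carries $D(v)$ onto $D(v)\cap A_m$ for each vertex $v\in A_m$, and carries every other dual cell into one of $A_1,\dots,A_{m-1}$.
\end{lem}

\begin{proof}
Put $V_i=A_i\cup\dots\cup A_m$, a 3-manifold. For each $i<m$ we find an isotopy of $V_i$ which preserves its intersections with $\Theta$ and with $A_1,\dots,A_{i-1}$, and which carries $D(v)\cap V_i$ onto $D(v)\cap V_{i+1}$ for all vertices $v\in V_{i+1}$. It necessarily carries the other dual cells of $V_i$ into $A_i$. The surface $\partial V_i$ has an outer collar in which $\Theta$ and $A_1,\dots,A_{i-1}$ are products, so the isotopy extends to $\partial B$ preserving these sets. Performing the isotopies in turn proves the lemma.

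Let $\Phi=A_i\cap V_{i+1}$, a properly embedded surface in $V_i$ and a full subcomplex of $K$. For $I\subset\{1,\dots,i-1\}$ put $A_I=\bigcap_{j\in I}A_j$, with $A_\emptyset=\partial B$. For a simplex $\sigma$ of $\Phi\cap A_I$, the set $\beta=D(\sigma)\cap A_I\cap\Phi$ is a ball whose boundary is a union of smaller balls of the same kind. It lies in the boundary of each of the balls
\[
\beta_+=D(\sigma)\cap A_I\cap A_i,\qquad \beta_-=D(\sigma)\cap A_I\cap V_{i+1},
\]
which have dimension one higher.

We construct a bicollar $c\colon\Phi\times[-1,1]\to V_i$ with $c(\beta\times[0,1])=\beta_+$ and $c(\beta\times[-1,0])=\beta_-$, by induction on $\dim\beta$. At each stage $c$ already embeds the ball $(\beta\times\{0\})\cup(\partial\beta\times[0,1])$ in $\partial\beta_+$, and such an embedding extends to a homeomorphism $\beta\times[0,1]\to\beta_+$. The same goes for $\beta_-$. Fullness of $\Phi$ ensures that $c$ is injective. The graph $\Theta$ meets $\beta_\pm$ only when $\sigma$ is a point of $\Theta\cap\Phi$. It then meets it in an unknotted arc starting at $\sigma$, and we choose the extension so that this arc is a fiber.

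The surface $c(\Phi\times\{1\})$ is the frontier of a derived neighborhood, so we can prolong $c$ to $\Phi\times[-1,2]$, keeping $\Theta$ and the $A_j$ with $j<i$ unions of fibers. The required isotopy slides along the fibers, taking $[-1,1]$ to $[-1,0]$.
\end{proof}

\begin{prop}\label{prop:flexible}
Let $(B,\Sigma)$ be a flexible block with a transverse pattern $A_1,\dots,A_m$.
\begin{enumerate}
\item Some hyperbolic structure has each of its facets inside one of the $A_i$.
\item If $m=2$, then the double of $(B,\Sigma)$ along $A_1$ is a flexible block.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be as in the definition of flexibility. The $A_i$ are subcomplexes of some iterated derived subdivision of $K$, with suitably chosen starring points \cite[Lemma 4]{Zee63}. This subdivision differs from an iterated barycentric one by an ambient isotopy preserving each simplex of $K$. So we may assume that $K$ satisfies the hypothesis of Lemma~\ref{lem:push}, and (1) follows.

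For (2), let $J$ be the restriction of $K$ to $A_2$, and apply Lemma~\ref{lem:push} to $K^{(r)}$. We get a structure $\Pi/H\cong B$ in which each facet lies either in $A_1$ or in a dual cell of $J^{(r)}$. Let $\A$ be the set of facets of $\Pi$ lying over $A_1$. The quotient of the polytope $W_\A\Pi$ by the orientation-preserving subgroup of $W_\A\rtimes H$ is the double of $B$ along $A_1$. Stabilizers over the double of $\Sigma$ still have even order, since they contain conjugates of the old ones.

The boundary of the doubled block is triangulated by the double $\widehat J$ of $J$. Each new facet is connected and lies in the union of the two copies of an old facet in $A_2$. It therefore lies in a dual cell of $\widehat J^{(r)}$. Since $r$ was arbitrary, the double is flexible.
\end{proof}

\subsection{Products of trees}

Let $\DD$ and $\DD'$ be 2-disks. All trees in them will meet the boundary exactly in their leaves. A \emph{tripod} is the cone on three points.

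\begin{lem}\label{lem:seed}
If $Y\subset\DD$ and $Y'\subset\DD'$ are tripods, then $(\DD\times\DD',Y\times Y')$ is a flexible block.
\end{lem}

\begin{proof}
The stabilizer in $\Lambda$ of a vertex $o$ of the tessellation is the group of all signed permutations of four coordinates. Let $G_0$ be the subgroup which changes an even number of signs, and let $G$ be generated by $G_0$ and the Klein four-group of permutations. Then $G$ has order $32$ and preserves orientation.

We compute the quotient of the sphere $S^3=\{\sum|x_i|=1\}$. First, $S^3/G_0$ is the double of a tetrahedron $\Delta$, or equivalently the suspension of $\partial\Delta$, and its singular set is the 1-skeleton of $\Delta$. The group $G/G_0$ acts by the suspensions of the three half-turns of $\Delta$. The quotient of $\partial\Delta$ is a 2-sphere with three branch points $a_1,a_2,a_3$, in which the 1-skeleton becomes a tripod with leaves $a_1,a_2,a_3$. So $S^3/G$ is a 3-sphere, and its singular set $\Theta$ is the union of this tripod with the suspension of $\{a_1,a_2,a_3\}$.

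Choose a circle $\gamma$ in the 2-sphere which passes through the $a_i$ and bounds a disk containing the tripod. This disk and the cones on $\gamma$ from the two poles are three pages of the standard open book with binding $\gamma$. Each page meets $\Theta$ in a tripod with leaves $a_1,a_2,a_3$. Hence $(S^3/G,\Theta)$ is the join of $(\partial\DD,\partial Y)$ and $(\partial\DD',\partial Y')$, and the cone on it is $(\DD\times\DD',Y\times Y')$.

Now apply Proposition~\ref{prop:fine} to the union $P$ of the sixteen cells containing $o$, and let $L$ be its nerve. Since $G$ is a 2-group, the quotients $P_r/G$ are hyperbolic structures on our block. The complex $K=L^{(2)}/G$ triangulates $(S^3/G,\Theta)$, and each facet of $P_{r+2}/G$ lies in a dual cell of $K^{(r)}$.
\end{proof}

\begin{cor}\label{cor:trees}
There are trees $T\subset\DD$ with $6$ leaves and $T'\subset\DD'$ with $18$ leaves such that $(\DD\times\DD',T\times T')$ is a flexible block.
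\end{cor}

\begin{proof}
Suppose $T$ has $k$ leaves, and let $e\subset\partial\DD$ be a short arc around one of them. Doubling $(\DD\times\DD',T\times T')$ along the ball $e\times\DD'$ replaces $T$ by a tree with $2k-2$ leaves. This preserves flexibility by Proposition~\ref{prop:flexible}(2). Starting from Lemma~\ref{lem:seed}, we double twice in the first factor and four times in the second.
\end{proof}

\subsection{The singular cube}

Let $Q=[0,1]^4$, and think of the last coordinate as time. In each facet of $Q$, join the center to the centers of its six square faces. The union of these segments is a graph $\X\subset\partial Q$ with eight vertices, which we call \emph{directions}. There are two time directions $t^-$ and $t^+$, and six \emph{spatial} directions. The spatial directions span the 1-skeleton of an octahedron, and $\X$ is the 1-skeleton of the suspension of this octahedron.

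A cycle in $\X$ is \emph{admissible} if it has one of the forms
\begin{equation}\label{eq:cycles}
(t^-,a,t^+,c),\qquad (t^{\pm},a,b),\qquad (t^-,a,b,t^+,c),
\end{equation}
where $a,b,c$ are distinct spatial directions and $a$ is perpendicular to $b$. This list is invariant under reversing any coordinate. By an \emph{arc of $\X$} in a facet $f$, we mean a union of two of the six segments in $f$.

\begin{lem}\label{lem:cube}
There is a flexible block $(Q,\Sigma)$, for which the facets of $Q$ form a transverse pattern, with the following property. To each arc $\alpha$ of $\X$ in a facet $f$ is assigned an unknotted proper arc $\alpha^*\subset f$ with the same endpoints. If $z$ is an admissible cycle, and $z^*$ is obtained by replacing each of its arcs $\alpha$ by $\alpha^*$, then $z^*$ bounds a disk $\Delta_z\subset\Sigma$ such that $(Q,\Delta_z)$ is homeomorphic to the cone on $(\partial Q,z^*)$.
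\end{lem}

\begin{proof}
Take $T$ and $T'$ from Corollary~\ref{cor:trees}, and let $\J$ be the join of $\partial T$ and $\partial T'$ in $\partial(\DD\times\DD')=\partial\DD*\partial\DD'$. In the open book with binding $\partial\DD$, the graph $\J$ consists of eighteen cones on $\partial T$, each in its own page.

We first find $\X$ inside $\J$. On the surface of the octahedron, choose a circle $\gamma$ meeting the 1-skeleton exactly in the six vertices, for example by perturbing a Hamiltonian cycle. The two disks that it bounds in this surface, and the cones on $\gamma$ from $t^-$ and $t^+$, are four pages of an open book. Each of the twelve edges of the octahedron is a proper arc in one of the first two pages, and we push these arcs into twelve distinct nearby pages. This gives a homeomorphism $\partial Q\to\partial(\DD\times\DD')$ taking $\X$ to a subgraph of $\J$. The spatial directions become the leaves of $T$, and $t^\pm$ become leaves of $T'$. Each edge $ab$ of the octahedron becomes a path $a,p_{ab},b$, where the $p_{ab}$ are twelve further leaves of $T'$. Sliding $p_{ab}$ along its edge, we may assume that it lies in the interior of a facet of $Q$. We extend the homeomorphism and use it to identify $Q$ with $\DD\times\DD'$.

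After isotopies of $\DD$ and $\DD'$, the trees $T$ and $T'$ agree with the cones on their leaves outside arbitrarily small central disks. Then the graph $(T\times T')\cap\partial Q$ is obtained from $\J$ by replacing each vertex with a tree in a small flat disk. Each path through a vertex of $\J$ has a unique counterpart through this tree, and the two differ by an isotopy of the small disk. Let $\alpha^*$ be the counterpart of $\alpha$. It is unknotted, because the disks involved lie in the interior of $f$.

As cycles of $\J$, those in \eqref{eq:cycles} have lengths $4$, $4$ and $6$. Given an admissible $z$, let $Y\subset T$ and $Y'\subset T'$ be the subtrees spanned by the leaves that it visits. They are both arcs or both tripods. So $(\DD,Y)$ and $(\DD',Y')$ are cones on their boundary pairs, and hence so is $(Q,Y\times Y')$. The curve $z^*$ lies in $(Y\times Y')\cap\partial Q$, and we let $\Delta_z$ be the cone on it.

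Let $\Sigma$ be the union of the disks $\Delta_z$. It is a union of squares of $T\times T'$, so $(Q,\Sigma)$ is a flexible block. Its boundary graph agrees with $\X$ near the 2-skeleton of $Q$, which gives transversality.
\end{proof}

We fix this block from now on. Let $E$ be the group of isometries of $\RR^4$ generated by the reflections in the facets of $Q$.

\begin{prop}\label{prop:fold}
There are a finite index subgroup $U<\Lambda$, a surjection $\psi\colon U\to E$, and an $E$-equivariant homeomorphism $\HH^4/\ker\psi\to\RR^4$, such that every point of $\HH^4$ lying over $E\Sigma$ has stabilizer of even order in $\ker\psi$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:flexible}(1), there is a hyperbolic structure $\Pi/H\cong Q$ in which each facet lies in a facet of $Q$. Let $W$ be generated by the reflections in all the facets of $\Pi$, and put $U=W\rtimes H$. Then $\HH^4/U=Q$ is compact, so $U$ has finite index in $\Lambda$.

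Define $\psi$ to be trivial on $H$, and to send the reflection in a facet of $\Pi$ to the reflection in the facet of $Q$ containing its image. This rule is $H$-invariant, and intersecting facets give equal or commuting reflections, so $\psi$ is a homomorphism. It is clearly onto. If $x\in\Pi$ lies over $y\in Q$, then $\psi$ maps the stabilizer of $x$ in $U$ onto the group $E_y$ generated by the reflections in the facets of $Q$ containing $y$. So $\HH^4/\ker\psi$ is obtained from $E\times Q$ by identifying $(g,y)$ with $(g',y)$ whenever $g^{-1}g'\in E_y$, and this space is $\RR^4$. The last assertion holds because $\ker\psi$ contains every conjugate of $H$ in $U$.
\end{proof}

\section{A universal singular set}

\subsection{Admissible surfaces}

For integers $m,n\geq2$, consider the box $[-m,m]^3\times[-n,n]$ and the subgroup $E'<E$ generated by the reflections in its facets. The map $-I\in E$ normalizes $E'$. Let $E_{m,n}$ consist of the orientation-preserving elements of $E'$ together with the products of $-I$ with the orientation-reversing ones. This is a finite index subgroup of $E$. The quotient
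\[
X_{m,n}=\RR^4/E_{m,n}
\]
is the double of the box modulo the free involution $\iota$ which applies $-I$ and exchanges the two copies. Equivalently, it is one box with antipodal boundary points identified, so it is $\RP^4$. It is tiled by unit cubes, each identified with $Q$ by the map $X_{m,n}\to\RR^4/E=Q$. Let $\Sigma_{m,n}\subset X_{m,n}$ be the image of $E\Sigma$.

A closed surface in $X_{m,n}$ is \emph{admissible} if it meets each tile either in the empty set or in the cone from the center on an admissible cycle.

\begin{lem}\label{lem:admissible}
Every admissible surface is carried into $\Sigma_{m,n}$ by a homeomorphism of $X_{m,n}$.
\end{lem}

\begin{proof}
Take the identity on the 2-skeleton of the tiling and on the 3-faces which the surface misses. Any other 3-face meets the surface in an arc $\alpha$ of $\X$, and there we choose a homeomorphism which fixes the boundary and takes $\alpha$ to $\alpha^*$. On the boundary of a tile with cycle $z$, we now have a homeomorphism taking $z$ to $z^*$. By Lemma~\ref{lem:cube}, it extends over the tile so as to take the cone on $z$ to $\Delta_z$. Over the remaining tiles we extend arbitrarily.
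\end{proof}

Boege, Hinojosa and Verjovsky \cite{BHV11} showed that a knotted 2-sphere can be moved into the 2-skeleton of the cubical lattice in $\RR^4$. We need a statement of this kind for all surfaces in $\RP^4$, using only the local pictures \eqref{eq:cycles}.

\begin{prop}\label{prop:surfaces}
Let $F\subset\RP^4$ be a closed, locally flat surface, possibly disconnected or non-orientable. Then for some $m$ and all sufficiently large $n$, there is a homeomorphism $\RP^4\to X_{m,n}$ taking $F$ to an admissible surface.
\end{prop}

\begin{proof}
We first work with the box $[-1,1]^4$, with coordinates $(x,y,h,t)$, and rescale at the end. In its double, the set $\{t\geq0\}$ is a 4-ball whose boundary $S$ is the double of $[-1,1]^3$. We obtain $\RP^4$ from this ball by identifying points of $S$ under $\iota$. Let $O$ be the 2-sphere obtained by doubling the square with coordinates $(x,y)$. Then $O\times(-1,1)$ is the complement of two disks in $S$. We draw link diagrams on $O$, with $h$ as the height.

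\emph{Describing $F$ by a link with bands.} Make $F$ transverse to $S/\iota=\RP^3$ and disjoint from the cell $\{t=1\}$, and put it in general position with respect to $t$. From each local minimum of $t$ on $F$ there is a descending arc to $S$ which is otherwise disjoint from $F$. Push the minimum along this arc and slightly through $S/\iota$. Its tip reappears at the antipodal point as a small disk with one maximum. So we may assume that $t$ has only saddles and maxima on the part of $F$ where $t>0$.

We now use the standard normal form for such a surface in a 4-ball (see \cite{KSS82} and \cite[Chapter 3]{Kam17}). There are disjoint bands attached to the $\iota$-invariant boundary link $\lambda_0\subset S$ such that surgery along them gives an unlink $\lambda_1$, and the surface is the trace of these surgeries capped off by disks with one maximum each. Any two such systems of disks bounded by $\lambda_1$ are isotopic relative to the boundary. So, to recover $F$, it is enough to perform the band surgeries and then remove $\lambda_1$ by \emph{any} sequence of isotopies and deletions of components along spanning disks that miss the rest of the link. We are also free to move $\lambda_0$ and its bands by an $\iota$-equivariant isotopy of $S$.

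\emph{Making the picture rectilinear.} By general position, the bands are disjoint from their images under $\iota$, so they descend to bands on a link in $S/\iota$. Take a diagram of this link on the projective plane $O/\iota$ in which each band has been shrunk to a small flat rectangle away from the crossings. After an isotopy of $O/\iota$, the diagram misses the corners of the square, and both the diagram and the sides of the bands consist of segments parallel to the $x$- and $y$-axes.

Lift this picture to $O$. We realize it by an $\iota$-invariant link whose height is a step function along the diagram, with vertical segments inserted at the jumps, and whose bands are horizontal. Call links of this form, invariant or not, \emph{rectilinear}. Here and below we choose the constant coordinates of all segments to be different from $0$ and $\pm1$.

\emph{Removing the unlink.} If $\lambda$ is a link and $\delta$ is a disk meeting it only in $\partial\delta$, then the \emph{move across $\delta$} replaces $\lambda$ by the mod 2 sum $\lambda+\partial\delta$. It is an isotopy when $\delta\cap\lambda$ is an arc, a band surgery when it is two arcs, and a deletion when it is all of $\partial\delta$. The moves across our bands turn $\lambda_0$ into a rectilinear unlink $\lambda_1$. Some sequence of Reidemeister moves on $O$ removes all the crossings from its diagram.

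Each Reidemeister move replaces an overpass $\alpha$ by another overpass $\alpha'$ with the same endpoints, where $\alpha\cup\alpha'$ is a simple closed curve on $O$. For a move of the first type, one of the two arcs passes over the adjacent part of the same strand. Since the diagram matters only up to isotopy of $O$, we may choose $\alpha'$ rectilinear. To realize the move, first raise the horizontal segments over $\alpha$, one at a time, to a common height above the rest of the link. Each step is an isotopy across a vertical rectangle. Then move across a horizontal disk at that height bounded by $\alpha\cup\alpha'$. When no crossings remain, raise each component in the same way and delete it across a horizontal disk.

\emph{Passing to the lattice.} Only finitely many coordinate values have been used. For a large $m$, apply to each of $x$, $y$ and $h$ an odd homeomorphism $[-1,1]\to[-m,m]$ which takes these values into $\frac12+\ZZ$. This commutes with $\iota$. All our links and disks are now subcomplexes of the cell structure on $S$ dual to its tiling by unit cubes. The 2-cells involved are squares, apart from bigons around the corners of $O$. The two edges at any corner of a 2-cell have perpendicular directions.

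We break each move into moves across single 2-cells. For isotopies and deletions this is possible because cellulated 2-disks are shellable. For a band, we narrow the gap between its two ends to a single row of squares by isotopies, do surgery across one square of the row, and cross the others by isotopies. In every resulting move, the 2-cell $q$ meets the current link in a nontrivial arc, in two opposite edges, or in all of $\partial q$. In particular the intersection has no isolated point.

Let $n$ be larger than the number of these moves, and perform the $k$-th move at time $t=k-\frac12$. The trace consists of the 2-cells at these times, joined by products of links with time intervals. By the first step, its image in $X_{m,n}$ is equivalent to $F$.

It remains to examine the tile centered at a point $(v,k-\frac12)$. Let $q$ be the 2-cell of the $k$-th move. If $v\notin q$, then the tile misses the surface or has the cycle $(t^-,a,t^+,c)$, where $a$ and $c$ are the directions of the link at $v$. Now let $v$ be a corner of $q$, with directions $a$ and $b$. If the link before the move uses neither direction at $v$, then it misses $v$, and the cycle is $(t^+,a,b)$. If it uses both, the cycle is $(t^-,a,b)$. If it uses $a$ and a third direction $c$, the cycle is $(t^-,a,b,t^+,c)$. All of these are admissible.
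\end{proof}

\subsection{Branched coverings}

A branched covering of a 4-manifold $X$ with branch set $F$ is determined by its monodromy $\pi_1(X\setminus F)\to S_d$ \cite{Fox57}. It is \emph{simple} if every meridian of $F$ is sent to a transposition. We use the following two theorems, due to Iori and Piergallini \cite{IP02} in the orientable case and to Bais, Piergallini and Zuddas \cite{BPZ25} in the non-orientable case.

\begin{thm}\label{thm:branched}
Let $M$ be a closed, connected PL 4-manifold. If $M$ is orientable, it is a simple covering of $S^4$ branched over a closed, embedded, locally flat surface. If $M$ is non-orientable, the same holds with $\RP^4$ in place of $S^4$.
\end{thm}

The next lemma is the orbifold form of the observation, used in \cite{Sta21}, that a link containing a universal sublink is universal.

\begin{lem}\label{lem:cover}
Let $\Gamma_0<\Lambda$ be such that $X=\HH^4/\Gamma_0$ is a closed 4-manifold. Let $F\subset X$ be a closed, locally flat surface such that every point over $F$ has stabilizer of even order. Let $M\to X$ be a finite, connected covering branched over $F$, in which the monodromy of each meridian has order at most two. Then $M\cong\HH^4/\Gamma$ for a finite index subgroup $\Gamma<\Gamma_0$.
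\end{lem}

\begin{proof}
Since $X$ has no boundary, $\Gamma_0$ contains no reflections. So the set $C\subset\HH^4$ of points with nontrivial stabilizer is a subcomplex of dimension at most two, and the stabilizer of each of its triangles is a cyclic group of rotations. The image $\bar C\subset X$ contains $F$, and we regard the monodromy as a transitive action of $\pi_1(X\setminus\bar C)$. There is an exact sequence
\[
1\to\pi_1(\HH^4\setminus C)\to\pi_1(X\setminus\bar C)\to\Gamma_0\to1 .
\]
The kernel is normally generated by the elements $\mu^k$, where $\mu$ is a meridian of a triangle of $\bar C$ and $k$ is the order of the corresponding stabilizer. If the triangle is not in $F$, then $\mu$ acts trivially. If it is in $F$, then $\mu^2$ acts trivially and $k$ is even. So the action factors through $\Gamma_0$. Let $\Gamma<\Gamma_0$ be the stabilizer of a sheet. The branched coverings $\HH^4/\Gamma\to X$ and $M\to X$ agree over $X\setminus\bar C$, so they are PL homeomorphic by the uniqueness of completions \cite{Fox57}.
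\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We restate the theorem for convenience.

\begin{mainthm}
Let $M$ be a closed, connected, smooth 4-manifold. Then $M$ is PL homeomorphic to $\HH^4/\Gamma$ for a finite index subgroup $\Gamma$ of $\Lambda$. The index can be taken arbitrarily large.
\end{mainthm}

\begin{proof}
By Theorem~\ref{thm:branched}, there is a simple covering $M\to\RP^4$ branched over a closed, locally flat surface $F$. In the orientable case, we obtain it by moving the branch surface into an open hemisphere of $S^4$ and composing with $S^4\to\RP^4$. By Proposition~\ref{prop:surfaces} and Lemma~\ref{lem:admissible}, for some $m$ and all large $n$ we can identify $\RP^4$ with $X_{m,n}$ so that $F\subset\Sigma_{m,n}$.

Put $\Gamma_0=\psi^{-1}(E_{m,n})$. By Proposition~\ref{prop:fold}, this is a finite index subgroup of $\Lambda$ with $\HH^4/\Gamma_0=X_{m,n}$, and every point over $F$ has stabilizer of even order. Lemma~\ref{lem:cover} now provides $\Gamma$. Its index in $\Lambda$ is at least $[E:E_{m,n}]=16m^3n$, which is as large as we please.
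\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
One direction is Theorem~\ref{thm:main}. Conversely, the underlying space of a closed hyperbolic orbifold can be triangulated. In a triangulated topological 4-manifold the vertex links are homotopy 3-spheres, and hence 3-spheres by Perelman's theorem. So the manifold is PL, and therefore smoothable.
\end{proof}

\begin{rmk}
Section 2 depends on the existence of a compact right-angled polytope, and there is none in $\HH^n$ for $n\geq5$. Our method therefore does not address Gromov's question in those dimensions.
\end{rmk}

\begin{thebibliography}{HLMW87}
\bibitem[Gro14]{Gro14}
M. Gromov, \emph{Manifolds: where do we come from? What are we? Where are we going?}, The Poincar\'e conjecture, Clay Math. Proc. \textbf{19}, Amer. Math. Soc., 2014, 81--144.
\end{thebibliography}

\end{document}
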